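# On the variation of multilinear ergodic averages

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Lacey and Thiele [11] proved $L^p$-bounds for the bilinear Hilbert transforms

$$\text{p.v.}\int f_1(x-t)f_2(x+\alpha t)\,\frac{dt}{t}.$$

Through Calderón's transference principle [4], refinements of these bounds govern the pointwise behaviour of bilinear ergodic sums. We study such sums with any number of factors, for transformations which need not commute.

Let $(X,\mu)$ be a probability space. Let $T_1,\dots,T_k$ be invertible measure preserving transformations of $X$ which generate a nilpotent group $G$ of step at most $d$. Given measurable functions $f_1,\dots,f_k$ bounded by $1$, put $\Phi_x(n):=\prod_j f_j(T_j^nx)$ and

$$A_M(x):=\frac1M\sum_{n=1}^M\Phi_x(n),\qquad H_M(x):=\sum_{0<|n|\le M}\frac{\Phi_x(n)}{n}. \tag{1}$$

Bergelson and Leibman [2] conjectured that $A_M$ converges almost everywhere. This would follow from almost everywhere finiteness, for some $r<\infty$, of the variation

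$$V^r(A_M:M\in\mathcal M):=\sup_{M_0<M_1<\dots\text{ in }\mathcal M}\Big(\sum_i|A_{M_i}-A_{M_{i-1}}|^r\Big)^{1/r}$$

with $\mathcal M=\mathbb N$.

For two powers of one transformation, convergence is due to Bourgain [3] and variational estimates to Do, Oberlin and Palsson [7]; see also [17]. Recent preprints [13] treat the triangular and trilinear Hilbert transforms, and convergence of $A_M$ for $T_j=T^j$ with $T$ mixing. Convergence for $T_j=T^j$ with $T$ distal is proved in [10]. For general $k$ and nilpotent $G$, Walsh [16] proved convergence in norm. For commuting transformations there are norm-variation estimates [8], which bound the pointwise variation over $N$ dyadic scales by a power of $N$.

We obtain a power of $\log N$, for every $k$ and every nilpotent group.

**THEOREM 1.** *There are constants $r,C<\infty$ depending only on $k$ and $d$ such that the following holds. If $\mathcal M\subset\mathbb N$ meets at most $N$ of the intervals $(2^{s-1},2^s]$, then for all $1\le p<\infty$*

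$$\big\|V^r(A_M:M\in\mathcal M)\big\|_p\le C\,(p+\log N)^C. \tag{2}$$

*Moreover, for almost every $x$,*

$$V^r(A_M(x):M\le L)=O\big((\log\log L)^C\big)\qquad\text{as }L\to\infty. \tag{3}$$

Thus at almost every point the averages of length at most $L$ make $O\big(\lambda^{-r}(\log\log L)^{Cr}\big)$ successive jumps of size $\lambda$. The same proof gives cancellation in the singular sums.

**THEOREM 2.** *There are constants $c>0$ and $C<\infty$ depending only on $k$ and $d$ such that for all integers $a\ge0$, $N\ge1$ and all $1\le p<\infty$*

$$\Big\|\sup_{2^a<M\le2^{a+N}}|H_M-H_{2^a}|\Big\|_p\le C\,p^C N^{1-c}. \tag{4}$$

*Moreover, $H_M(x)=O\big((\log M)^{1-c}\big)$ for almost every $x$.*

Taking $T_jx=x+2^{-m}\alpha_j$ on the circle and letting $m\to\infty$, one obtains (4) for the maximally truncated $k$-linear Hilbert transform of periodic functions, uniformly in the slopes $\alpha_j$. In the commutative case a bound $o(N)$ for fixed truncations is due to Tao [15] and Zorin-Kranich [18], and a power saving to Durcik, Kovač and Thiele [9]. The new features of Theorem 2 are the nilpotent group and a saving which does not deteriorate as $p$ grows.

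Both theorems fall short of what is conjectured. We do not remove $\log N$ from (2), so we do not prove convergence of $A_M$. Nor do we prove boundedness of the multilinear Hilbert transform.

The proof eliminates one transformation at a time by means of dual functions. This idea is Walsh's [16], and the induction which makes it terminate is a form of the one of Bergelson [1] and Leibman [12]. The point at which we depart from [16] is that our dual functions are averages over very sparse sets of base points, normalized to be bounded by $1$. One such function lowers the energy by a fixed amount however sparse the set is. The sparseness is paid for by Hölder's inequality with an exponent of logarithmic size, in the spirit of Croot and Sisask [6]. The comparison of two base points on one orbit is also reminiscent of the return times argument in the appendix to [5].

## 2. Preliminary remarks on the oscillation

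In this section we reduce both theorems to a single estimate.

For a bounded function $g$ on $\mathbb Z$ and an integer $s\ge0$ let

$$\|g\|_s:=2^{-s}\max_H\Big|\sum_{n\in H}g(n)\Big|,$$

where $H$ runs over the intervals contained in $[-2^s,2^s]$. For $s<s'$ define

$$\operatorname{osc}(g;s,s'):=\inf_{z\in\mathbb C}\big(\|g-z\|_s+\|g-z\|_{s'}\big).$$

This is a seminorm in $g$. It is at most $6\|g\|_\infty$, and it depends only on the values of $g$ in $[-2^{s'},2^{s'}]$.

Fix a finite nonempty set $S$ of nonnegative integers. A *chain* is a family of pairs $(s_i,s_i')$ of elements of $S$ with $s_1<s_1'\le s_2<s_2'\le\cdots$. For an integer $J\ge1$ put

$$W_J(g):=\frac1J\,\sup\sum_i\operatorname{osc}(g;s_i,s_i'),$$

the supremum being taken over the chains with at most $J$ pairs.

**PROPOSITION 1.** *There are $c_0>0$ and $C$ depending only on $k$ and $d$ such that for all $S$, all $J\ge1$ and all $p\ge\max\{4,\log|S|\}$*

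$$\|W_J(\Phi_x)\|_{L^p(d\mu(x))}\le C\,p^C J^{-c_0}. \tag{5}$$

We deduce Theorem 1. Let $S$ consist of those $s$ for which $\mathcal M$ meets $(2^{s-1},2^s]$, together with one larger integer. For $M\in(2^{s-1},2^s]$ and any constant $z$ we have $|A_M-z|\le2\|\Phi_x-z\|_s$. Hence an increment of $A_M$ between the intervals with indices $s<s'$ is at most $2\operatorname{osc}(\Phi_x;s,s')$. An increment within the interval with index $s$ is at most $4\operatorname{osc}(\Phi_x;s,s^+)$, where $s^+$ is the successor of $s$ in $S$.

Every increment is at most $2$. Since $|A_{M+1}-A_M|\le2/(M+1)$, so is the sum of the increments within one interval. With $q:=2/c_0$ and $r:=q+1$ it follows that

$$V^r(A_M:M\in\mathcal M)^r\le C\,O,\qquad O:=\sup_{\text{chains}}\sum_i\operatorname{osc}(\Phi_x;s_i,s_i')^q.$$

If $i\ge2^l$, then the $i$-th largest oscillation in a chain is at most $W_{2^l}(\Phi_x)$. Therefore

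$$V^r(A_M:M\in\mathcal M)\le C\big(1+O^{1/q}\big)\le C\Big(1+\sum_{l\ge0}2^{l/q}\,W_{2^l}(\Phi_x)\Big).$$

Now (2) follows from (5), after increasing $p$ to $\max\{p,4,\log(N+1)\}$.

To get (3), apply (2) with $\mathcal M=[1,2^{2^i}]$ and $p=i$. By Chebyshev's inequality the variation over this set is at most $C'i^{C}$ outside a set of measure $e^{-i}$. The Borel–Cantelli lemma then gives (3).

For Theorem 2 let $S=\{a+1,\dots,a+N+1\}$. The kernel $1/n$ is odd, so we may subtract a constant from $\Phi_x$. Summation by parts shows for $2^{s-1}<M\le2^s$ that

$$|H_M-H_{2^{s-1}}|\le4\inf_z\|\Phi_x-z\|_s\le4\operatorname{osc}(\Phi_x;s,s+1).$$

Hence the supremum in (4) is at most $4N\,W_N(\Phi_x)$. By (5) its $L^p$-norm is at most $C(p+\log N)^CN^{1-c_0}$, and so at most $C'p^CN^{1-c_0/2}$. Apply this with $a=0$, $p=1$ and $N=2^i$, divide by $N^{1-c_0/4}$, and sum over $i$. This gives the almost everywhere statement. Theorem 2 follows with $c=c_0/4$.

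## 3. Reduction to the removal of one transformation

Let $\mathcal T$ be a finite subset of $G$. A *product on $\mathcal T$* is a function

$$\Phi_x(n)=\prod_{T\in\mathcal T}f_T(T^nx)$$

with measurable $f_T:X\to[-1,1]$. The product on the empty set is the constant $1$. It suffices to prove (5) for products on sets of at most $k$ elements, since we can split each $f_j$ into real and imaginary parts and multiply together the functions attached to equal transformations.

For $U\in\mathcal T$ and $h\in\mathbb Z$ define

$$\mathcal T(U,h):=\bigcup_{T\in\mathcal T\setminus\{U\}}\{T,\;U^{-h}TU^h\}. \tag{6}$$

We call $U$ the *pivot* of this operation.

**PROPOSITION 2.** *There is an absolute constant $C_0\ge1$ such that the following holds. Let $p\ge\max\{4,\log|S|\}$, $J\ge1$ and $U\in\mathcal T$. Assume that for every $h\in\mathbb Z$, every product $\Phi'$ on $\mathcal T(U,h)$ satisfies $\|W_J(\Phi'_x)\|_p\le b$. Then every product $\Phi$ on $\mathcal T$ satisfies, for all $0<\theta\le\frac12$,*

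$$\|W_J(\Phi_x)\|_p\le C_0\,\theta+C_0\,p\,\theta^{-4}\Big(b+\frac1J\Big). \tag{7}$$

We say that the empty set has *order* $0$. For $m\ge1$ we say that $\mathcal T$ has order at most $m$ if it is empty, or if there is a $U\in\mathcal T$ such that $\mathcal T(U,h)$ has order at most $m-1$ for all $h$. The following lemma is proved in Section 7.

**LEMMA 1.** *Every subset of $G$ with at most $k$ elements has order at most $m(k,d)$, a number depending only on $k$ and $d$.*

We show that these two statements imply Proposition 1. We claim that every product on a set of order at most $m$ satisfies

$$\|W_J(\Phi_x)\|_p\le(33\,C_0\,p)^m\,J^{-5^{-m}}. \tag{8}$$

For the empty set the left side vanishes. Assume (8) for $m-1$ and write $\gamma:=5^{-(m-1)}$. Apply (7) with $b=(33C_0p)^{m-1}J^{-\gamma}$ and $\theta=\frac12J^{-\gamma/5}$. Since $1/J\le b$, we obtain the bound

$$C_0J^{-\gamma/5}+32\,C_0\,p\,(33C_0p)^{m-1}J^{-\gamma/5}.$$

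This is at most the right side of (8). By Lemma 1, Proposition 1 holds with $c_0=5^{-m(k,d)}$.

## 4. Reduction to a statement on the integers

A *dyadic interval* is a set $[i2^t,(i+1)2^t)\cap\mathbb Z$ with $i\in\mathbb Z$ and $t\ge0$. For $s\in S$ and $u\in\mathbb Z$ let $I_s(u)$ be the dyadic interval of length $2^{s+4}$ which contains $u$. Let $I^*:=I_{\max S}(0)$. We give $I^*$ the normalized counting measure and denote averages over it by $\mathbb E_u$.

Call $s$ *central* for $u$ if $u+[-2^s,2^s]\subset I_s(u)$. For fixed $s$ this fails for one eighth of the points of $I^*$. Define $W_J^u(g)$ like $W_J(g)$, but admit only pairs both of whose entries are central for $u$. A given pair is admitted for at least three quarters of all $u$. Applying this to an extremal chain, we find for every $g$

$$W_J(g)\le\tfrac43\,\mathbb E_u\,W_J^u(g). \tag{9}$$

Write $\tau_ug(n):=g(u+n)$. The next proposition makes no reference to transformations.

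**PROPOSITION 3.** *Let $F$ and $\Psi_v$, $v\in I^*$, be functions from $\mathbb Z$ to $[-1,1]$. Let $p\ge\max\{4,\log|S|\}$, $J\ge1$ and $0<\theta\le\frac12$. Define*

$$B(u):=\Big(\sum_{s\in S}\frac1{|I_s(u)|}\sum_{v\in I_s(u)}W_J\big(\tau_u(\Psi_v\Psi_u)\big)^p\Big)^{1/p}.$$

*Then, with an absolute constant $C$,*

$$\Big(\mathbb E_u\,W_J^u\big(\tau_u(F\Psi_u)\big)^p\Big)^{1/p}\le C\theta+C\,p\,\theta^{-4}\Big(\big(\mathbb E_uB(u)^p\big)^{1/p}+\frac1J\Big). \tag{10}$$

In the rest of this section we derive Proposition 2 from Proposition 3. Let $\Phi$ be a product on $\mathcal T$ and put

$$\psi_x(n):=\prod_{T\in\mathcal T\setminus\{U\}}f_T(T^nx),\qquad \Phi^h_x(n):=\psi_{U^hx}(n-h)\,\psi_x(n).$$

We have

$$f_T(T^{n-h}U^hx)=(f_T\circ T^{-h}U^h)\big((U^{-h}TU^h)^nx\big).$$

Hence $\Phi^h$ is a product on $\mathcal T(U,h)$, and $\|W_J(\Phi^h_x)\|_p\le b$ by hypothesis.

Fix $x\in X$ and define

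$$F(n):=f_U(U^nx),\qquad \Psi_v(n):=\psi_{U^vx}(n-v).$$

Then

$$\tau_u(F\Psi_u)=\Phi_{U^ux},\qquad \tau_u(\Psi_v\Psi_u)=\Phi^{v-u}_{U^ux}. \tag{11}$$

By (9), Jensen's inequality and the invariance of $\mu$ under $U$,

$$\int W_J(\Phi_x)^p\,d\mu(x)\le\big(\tfrac43\big)^p\int\mathbb E_u\,W_J^u(\Phi_{U^ux})^p\,d\mu(x).$$

By the second identity in (11), and invariance again,

$$\int\mathbb E_uB(u)^p\,d\mu(x)\le\sum_{s\in S}2^{-s-4}\sum_{|h|<2^{s+4}}\int W_J(\Phi^h_x)^p\,d\mu(x)\le2|S|\,b^p.$$

We take the $L^p(\mu)$-norm of both sides of (10). Since $(2|S|)^{1/p}\le2e$, this gives (7).

## 5. The decomposition of $F$

We prove Proposition 3. Let $g$ be the least integer with $2^g\ge\theta^{-2}$, and put

$$K:=\lceil2\theta^{-2}\rceil,\qquad \delta:=\frac{\theta^p}{2^{2g+1}|S|}.$$

Since $2^{2g+1}<8\theta^{-4}$ and $p\ge\max\{4,\log|S|\}$, we have

$$\delta^{-1/p}\le5\theta^{-2}. \tag{12}$$

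Let $\mathcal I$ be the family of all intervals $I_s(u)$ with $s\in S$ and $u\in I^*$. The *cells* of $I\in\mathcal I$ are its dyadic subintervals of length $\max\{1,2^{-g}|I|\}$. A subinterval of $I$ is *admissible* if it is a nonempty union of cells. There are at most $2^{2g}$ admissible subintervals of $I$. The proof has four steps.

*Step 1.* To each $I\in\mathcal I$ we attach a function $R_I$ on $I$ and a counter $\kappa_I\in\{0,\dots,K-1\}$. We start with $R_{I^*}:=F$ and $\kappa_{I^*}:=0$, and proceed from longer to shorter intervals.

Assume $R_I$ and $\kappa_I$ are defined. For an admissible $H\subset I$ and a sign $\varepsilon$ let

$$E(I,H,\varepsilon):=\Big\{v\in I:\ \varepsilon\sum_{n\in H}R_I(n)\Psi_v(n)>\theta|I|\Big\}. \tag{13}$$

Call $I$ *active* if one of these sets has more than $\delta|I|$ elements. In that case pick one such set $E_I=E(I,H_I,\varepsilon_I)$ and define

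$$D_I:=\varepsilon_I\,1_{H_I}\,\frac1{|E_I|}\sum_{v\in E_I}\Psi_v.$$

We have $|D_I|\le1$ and $\sum_{n\in I}R_I(n)D_I(n)>\theta|I|$. Consequently

$$\sum_{n\in I}\big(R_I(n)-\theta D_I(n)\big)^2\le\sum_{n\in I}R_I(n)^2-\theta^2|I|. \tag{14}$$

Observe that the gain in (14) does not depend on $\delta$.

Each maximal interval of $\mathcal I$ strictly contained in $I$ receives the restriction of a function, and a counter, according to the following rule.

(i) If $I$ is not active, it receives $R_I$ and $\kappa_I$.

(ii) If $I$ is active and $\kappa_I<K-1$, it receives $R_I-\theta D_I$ and $\kappa_I+1$.

(iii) If $I$ is active and $\kappa_I=K-1$, it receives $F$ and $0$.

An active interval with $\kappa_I=K-1$ is called a *restart*.

By construction, on each $I\in\mathcal I$ we have

$$F=R_I+\theta\sum_{I'}D_{I'}, \tag{15}$$

where $I'$ runs over $\kappa_I$ active intervals which strictly contain $I$. In particular

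$$|R_I|\le1+(K-1)\theta\le3\theta^{-1}. \tag{16}$$

*Step 2.* We remove a small set of points $u$. Let $\nu(u)$ be the number of active intervals which contain $u$. In Section 6 we prove:

**LEMMA 2.** *For every integer $l\ge0$, the set of $u\in I^*$ with $\nu(u)\ge lK$ has measure at most $2^{-l}$.*

Call $u$ *exceptional* if either $\nu(u)\ge K\lceil p\log_2(1/\theta)\rceil$, or $u$ belongs to one of the sets (13) for an interval $I$ which is not active. The first possibility has measure at most $\theta^p$ by Lemma 2. The second has measure at most $|S|\,2^{2g+1}\delta=\theta^p$. Since $W_J^u(\tau_u(F\Psi_u))\le6$, the exceptional points contribute at most $12\theta$ to the left side of (10).

From now on fix a point $u$ which is not exceptional. Then

$$\nu(u)\le6\,p\,\theta^{-3}. \tag{17}$$

*Step 3.* We estimate the remainder $R_I$. Let $s$ be central for $u$, and assume that $I=I_s(u)$ is not active. As $u$ is not exceptional, every admissible $H\subset I$ satisfies

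$$\Big|\sum_{n\in H}R_I(n)\Psi_u(n)\Big|\le\theta|I|.$$

An arbitrary subinterval of $I$ becomes admissible or empty after removing at most $2\cdot2^{-g}|I|\le2\theta^2|I|$ points. By (16), the corresponding sum over it is at most $7\theta|I|$ in modulus. Since $s$ is central and $|I|=16\cdot2^s$, we conclude that

$$\|\tau_u(R_I\Psi_u)\|_s\le112\,\theta. \tag{18}$$

*Step 4.* Take a chain of at most $J$ pairs whose entries are central for $u$. Call a pair $(s,s')$ of this chain *clean* if there is no $t\in S$ with $s\le t\le s'+g$ for which $I_t(u)$ is active.

The intervals $[s,s']$ in the chain have integer endpoints and disjoint interiors. Hence at most $g+2$ of them meet a given interval $[t-g,t]$. So at most $(g+2)\nu(u)$ pairs are not clean, and each of them has oscillation at most $6$.

Let $(s,s')$ be clean and write $R:=R_{I_{s'}(u)}$. Neither $I_s(u)$ nor $I_{s'}(u)$ is active, and $R_{I_s(u)}$ is the restriction of $R$. Therefore (18) applies to $R$ at both $s$ and $s'$.

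Consider (15) for the interval $I_{s'}(u)$. Each $I'$ in the sum is of the form $I_t(u)$ with $t>s'+g$. Thus $I_{s'}(u)$ lies in a single cell of $I'$, and $1_{H_{I'}}$ is constant on $I_{s'}(u)$. On this interval we have therefore

$$F\Psi_u=R\Psi_u+\theta\sum_{I'}\frac{\sigma_{I'}}{|E_{I'}|}\sum_{v\in E_{I'}}\Psi_v\Psi_u,\qquad\sigma_{I'}\in\{-1,0,1\}.$$

As $s'$ is central, this identity covers all the values on which the oscillation depends. It follows that

$$\operatorname{osc}\big(\tau_u(F\Psi_u);s,s'\big)\le224\,\theta+\theta\sum_{\substack{I\ni u\\ I\text{ active}}}\frac1{|E_I|}\sum_{v\in E_I}\operatorname{osc}\big(\tau_u(\Psi_v\Psi_u);s,s'\big).$$

We sum over the chain, divide by $J$, and take the supremum over chains. This gives

$$W_J^u\big(\tau_u(F\Psi_u)\big)\le224\,\theta+\frac{6(g+2)\nu(u)}J+\theta\sum_{\substack{I\ni u\\ I\text{ active}}}\frac1{|E_I|}\sum_{v\in E_I}W_J\big(\tau_u(\Psi_v\Psi_u)\big). \tag{19}$$

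Now we use that $p$ is large. By Hölder's inequality, the bound $|E_I|>\delta|I|$, and (12), each active $I\ni u$ satisfies

$$\frac1{|E_I|}\sum_{v\in E_I}W_J\big(\tau_u(\Psi_v\Psi_u)\big)\le\Big(\frac1{\delta|I|}\sum_{v\in I}W_J\big(\tau_u(\Psi_v\Psi_u)\big)^p\Big)^{1/p}\le5\,\theta^{-2}B(u).$$

We insert this, estimate (17) and the bound $g+2\le4\theta^{-1}$ into (19). For every $u$ which is not exceptional we obtain

$$W_J^u\big(\tau_u(F\Psi_u)\big)\le224\,\theta+144\,p\,\theta^{-4}J^{-1}+30\,p\,\theta^{-4}B(u).$$

Together with Step 2 this proves (10). Only Lemmas 1 and 2 remain to be shown.

## 6. Counting the active intervals

We prove Lemma 2. Call $I\in\mathcal I$ *initial* if $I=I^*$, or if $I$ has received its data by rule (iii). Then $R_I=F$ and $\kappa_I=0$.

Fix an initial interval $I$. Let $\mathcal A$ be the set of active intervals $I'\subset I$ for which there is no restart $I''$ with $I'\subsetneq I''\subset I$. Subtract the functions $\theta D_{I'}$, $I'\in\mathcal A$, from $F$ in order of decreasing length of $I'$. When the turn of $I'$ comes, the current function coincides on $I'$ with $R_{I'}$. By (14), the subtraction lowers the sum of the squares over $I$ by at least $\theta^2|I'|$. Hence

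$$\theta^2\sum_{I'\in\mathcal A}|I'|\le\sum_{n\in I}F(n)^2\le|I|. \tag{20}$$

A point of $I$ which lies in a restart contained in $I$ belongs to $K$ intervals of $\mathcal A$. By (20), such points number at most

$$\frac{|I|}{K\theta^2}\le\frac{|I|}2.$$

The maximal intervals of $\mathcal I$ strictly inside a restart are initial and pairwise disjoint. By induction on $l$, the set of points which lie in at least $l$ restarts has measure at most $2^{-l}$. Along the intervals containing a given point, every $K$-th active one is a restart. So a point with $\nu(u)\ge lK$ lies in at least $l$ restarts, and Lemma 2 follows.

## 7. The combinatorics on the group

We prove Lemma 1. Let $G_1:=G$ and $G_{i+1}:=[G,G_i]$, so that $G_{d+1}$ is trivial. A *move* consists in our choosing a pivot $U\in\mathcal T$, after which $\mathcal T$ is replaced by $\mathcal T(U,h)$ for an integer $h$ over which we have no control. A move at most doubles the number of elements.

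We prove the following assertion by descending induction on $i\in\{1,\dots,d+1\}$.

*For each $k$ there is a number $m_i(k)$, depending also on $d$, with the following property. If $\mathcal T$ has at most $k$ elements and $\mathcal C$ is a coset of $G_i$, then at most $m_i(k)$ moves, all with pivots in $\mathcal C$, suffice to reach a set disjoint from $\mathcal C$.*

If $i=d+1$, then $\mathcal C=\{U\}$. If $U\notin\mathcal T$, no move is needed. Otherwise one move with pivot $U$ suffices, because $U^{-h}TU^h=U$ implies $T=U$.

Let $i\le d$ and $U\in\mathcal C$. Each $T\in\mathcal C$ can be written as $T=UZ$ with $Z\in G_i$, and

$$U^{-h}TU^h=U\,(U^{-h}ZU^h)\in UZ\,G_{i+1}=T\,G_{i+1}.$$

Thus conjugation by $U^h$ maps every coset of $G_{i+1}$ contained in $\mathcal C$ onto itself. Being a bijection of $G$, it also preserves the complement of each such coset. Consequently, if one of these cosets is disjoint from $\mathcal T$, it remains so after any move with pivot in $\mathcal C$.

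At most $k$ of the cosets of $G_{i+1}$ in $\mathcal C$ meet $\mathcal T$. We clear them one after the other by the inductive hypothesis. Define

$$k_0:=k,\qquad k_{l+1}:=2^{m_{i+1}(k_l)}\,k_l.$$

After $l$ cosets have been dealt with, the set has at most $k_l$ elements. Hence the assertion holds with

$$m_i(k):=\sum_{l<k}m_{i+1}(k_l).$$

For $i=1$ the coset is $G$ itself, so we reach the empty set in at most $m_1(k)$ moves. This proves Lemma 1, and with it Theorems 1 and 2.

## References

[1] V. Bergelson, Weakly mixing PET, *Ergodic Theory Dynam. Systems* **7** (1987), 337–349.

[2] V. Bergelson and A. Leibman, A nilpotent Roth theorem, *Invent. Math.* **147** (2002), 429–470.

[3] J. Bourgain, Double recurrence and almost sure convergence, *J. Reine Angew. Math.* **404** (1990), 140–161.

[4] A. P. Calderón, Ergodic theory and translation-invariant operators, *Proc. Nat. Acad. Sci. U.S.A.* **59** (1968), 349–353.

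[5] J. Bourgain, Pointwise ergodic theorems for arithmetic sets, with an appendix joint with H. Furstenberg, Y. Katznelson and D. Ornstein, *Publ. Math. IHÉS* **69** (1989), 5–45.

[6] E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, *Geom. Funct. Anal.* **20** (2010), 1367–1396.

[7] Y. Do, R. Oberlin and E. Palsson, Variation-norm and fluctuation estimates for ergodic bilinear averages, *Indiana Univ. Math. J.* **66** (2017), 55–99.

[8] F. van Doorn, P. Durcik, J. Roos, L. Slavíková and C. Thiele, A blueprint for the formalization of norm-variation of multiple ergodic averages for commuting transformations, arXiv:2608.27321.

[9] P. Durcik, V. Kovač and C. Thiele, Power-type cancellation for the simplex Hilbert transform, *J. Anal. Math.* **139** (2019), 67–82.

[10] W. Huang, S. Shao and X. Ye, Pointwise convergence of multiple ergodic averages and strictly ergodic models, *J. Anal. Math.* **139** (2019), 265–305.

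[11] M. Lacey and C. Thiele, On Calderón's conjecture, *Ann. of Math.* **149** (1999), 475–496.

[12] A. Leibman, Multiple recurrence theorem for measure preserving actions of a nilpotent group, *Geom. Funct. Anal.* **8** (1998), 853–931.

[13] OpenAI, *Annular variation of the triangular Hilbert transform at the symmetric point*; *An $L^3$ bound for the trilinear Hilbert transform*; *Pointwise multiple ergodic averages for mixing transformations*, preprints, 2026, github.com/openai/math.

[15] T. Tao, Cancellation for the multilinear Hilbert transform, *Collect. Math.* **67** (2016), 191–206.

[16] M. Walsh, Norm convergence of nilpotent ergodic averages, *Ann. of Math.* **175** (2012), 1667–1688.

[17] Y. Zeng and D. Fan, Variational estimates for the bilinear Hilbert transform, arXiv:2611.20852.

[18] P. Zorin-Kranich, Cancellation for the simplex Hilbert transform, *Math. Res. Lett.* **24** (2017), 581–592.
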